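\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Gal{{\rm Gal}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{Finite $p$-class field towers\\ with almost the maximal number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By the theorem of Golod and Shafarevich, if the $p$-class field tower of a number field is finite, then the $p$-rank of its class group is less than $2+2\sqrt{r_1+r_2+1}$. We prove that for every prime $p$ this bound is optimal up to an additive constant. Namely, for each $n\geq 8$ we construct a totally real field of degree $p^n$ whose $p$-class field tower is finite and whose class group has $p$-rank greater than $2\sqrt{p^n}-2p^3-5p^2$.
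\end{abstract}

\section{Introduction}

A prime $p$ is fixed once and for all. For a number field $k$, we write $\nu(k)=r_1+r_2$ for the number of its infinite places and $d_p(k)$ for the $p$-rank of its class group. A real place that becomes complex in an extension counts as ramified. Subgroups of profinite groups are closed and homomorphisms are continuous. The lower central series of a pro-$p$ group $G$ is $\gamma_j(G)$, and we put $G_{(2)}=G^p[G,G]$ and $G_{(3)}=G_{(2)}^p[G,G_{(2)}]$.

Our subject is the {\it $p$-class field tower} of $k$, that is, its maximal unramified pro-$p$ extension $L(k)$. The group $G(k)=\Gal(L(k)/k)$ has $d_p(k)$ generators and, by a theorem of Shafarevich, at most $d_p(k)+\nu(k)$ relations. A non-trivial finite $p$-group with $d$ generators needs more than $d^2/4$ relations. These two facts give the classical solution of the class field tower problem \cite{GS,Roq}:
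\begin{equation}\label{gs}
\text{if $G(k)$ is finite, then}\quad d_p(k)<2+2\sqrt{\nu(k)+1}.
\end{equation}

How much is lost in (\ref{gs})? The algebraic half of the argument is known to lose little. Wisliceny \cite{Wis} found finite $p$-groups with $d$ generators and $\frac{d^2}4+O(d)$ relations. Iyudu and Shkarin \cite{IS} developed his method to determine the exact minimal number of relations of a finite dimensional quadratic semigroup algebra. The survey \cite{Er} has more on this subject. Such examples leave the arithmetic question open, because they do not supply a field with so few units.

Ozaki \cite{Oz} proved that every finite $p$-group $G$ is isomorphic to some $G(K)$. Hajir, Maire and Ramakrishna \cite{HMR1} showed that for odd $p$ one can take $[K:\Q]\leq p^2|G|$, which guarantees a rank logarithmic in the degree. The best result known to us is due to Kim \cite{Kim}. He proved that for odd $p$ the least degree of a field with $G(K)\cong\F_p^m$ has order of magnitude $m^2$. His degree bound corresponds to a rank of about $\sqrt{2\nu(K)/p}$.

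We start from a statement of the same kind. It is essentially the elementary abelian case of Kim's result, and we include a short proof since we need other base fields and the prime $2$.

\begin{theorem}\label{main1}
Let $d_p(k)=0$, $m\geq1$ and $\binom{m+1}2<\nu(k)$. Then there is a cyclic extension $K/k$ of degree $p$, unramified at infinity, with $G(K)\cong\F_p^m$.
\end{theorem}

These fields miss (\ref{gs}) by the factor $\sqrt{2p}$, for two reasons. An abelian group needs about $d^2/2$ relations rather than $d^2/4$. Also, only the units of $k$, a fraction $1/p$ of those of $K$, are put to work. Our main result removes both losses.

\begin{definition}
A number field $k$ is {\it admissible} if either $p$ is odd and $\mu_p\not\subset k$, or $p=2$ and $\zeta_{16}+\zeta_{16}^{-1}\in k$.
\end{definition}

\begin{theorem}\label{main2}
Let $k$ be admissible, $d_p(k)=0$ and $\nu(k)\geq4p^3$. Then there is an extension $K/k$ of degree $p^3$, unramified at infinity, such that $G(K)$ is finite and
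$$
d_p(K)>2\sqrt{\nu(K)}-2p^3-5p^2.
$$
\end{theorem}

The layers of the cyclotomic $\Z_p$-extension of $\Q$ are totally real and have class number prime to $p$ \cite[Theorem~10.4]{Wash}. The layer of degree $p^{n-3}$ satisfies the hypotheses when $n\geq8$.

\begin{corollary}
For each $n\geq8$ there is a totally real field $K$ of degree $p^n$ with a finite $p$-class field tower and $d_p(K)>2\sqrt{p^n}-2p^3-5p^2$.
\end{corollary}

Thus, for every $p$, the bound (\ref{gs}) can be improved by at most an additive constant. We do not determine the best constant.

The first loss is removed by the idea behind \cite{IS,Wis}: the generators are ordered, and each relation ties a product of two high generators to a product of two low ones, so that it disposes of both. The second is removed by an analog of the extension construction of \cite{IS}, in which a new letter is threaded through the relations of a smaller system. Here the new letter generates $\Gal(K/k)$, and each unit of $k$ pays for $p$ relations of $G(K)$. The arithmetic tools we borrow are credited where they are used.

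\section{Proof of Theorem~\ref{main1}}

A prime $v$ of $k$ is {\it tame} if the order $|v|$ of its residue field is $1$ modulo $p$. The Galois group of the maximal pro-$p$ extension of $k_v$ then has generators $\sigma_v,\tau_v$ and the single relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{|v|}$, where $\tau_v$ generates the inertia group. We use the same symbols for their images in global Galois groups. We are free to conjugate the pair, to change the generator $\tau_v$ of the inertia group, and to multiply $\sigma_v$ by a power of $\tau_v$. For a finite set $S$ of tame primes, $G_S$ is the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $S$.

A {\it character} is a homomorphism to $\F_p$. Local Galois characters are identified with characters of $k_v^*$ by reciprocity. Let $B\subset k^*/k^{*p}$ consist of the classes all of whose valuations are divisible by $p$. Then
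$$
\dim B=d_p(k)+\nu(k)-1+\theta,
$$
where $\theta=1$ if $\mu_p\subset k$ and $\theta=0$ otherwise. A tame prime $v$ gives a linear form $\lambda_v$ on $B$, defined by $\psi(\beta)=\psi(\tau_v)\lambda_v(\beta)$ for all local characters $\psi$ at $v$. By Chebotarev's theorem for $k(\mu_p,\sqrt[p]B)$, there is a set of tame primes whose forms are a basis of the dual space $B^*$. We need the following theorem of Shafarevich and Koch \cite[Chapters 6 and 11]{Koch}.

\begin{proposition}\label{koch}
Suppose that the forms $\lambda_v$, $v\in S$, span $B^*$. Then the minimal number of generators of $G_S$ is $d_p(k)+|S|-\dim B$. In any minimal presentation of $G_S$, the relation subgroup is normally generated by the elements $\hat\sigma_v\hat\tau_v\hat\sigma_v^{-1}\hat\tau_v^{-|v|}$, $v\in S$, where $\hat\sigma_v,\hat\tau_v$ are any lifts of $\sigma_v,\tau_v$ to the free group.
\end{proposition}

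The next lemma is a standard variant of the theorem of Gras and Munnier \cite{GM}.

\begin{lemma}\label{one}
Let $M$ be a number field and $Z$ be a finite set of its places containing those above $p$ and $\infty$. Let $\psi_z$, $z\in Z$, be local characters. Let $Y\subset M^*/M^{*p}$ be the finite group of classes whose valuations outside $Z$ are divisible by $p$. Suppose that $M'/M$ is a finite Galois extension with $\mu_p\subset M'$, and that $\psi_Z=\sum_z\psi_z$ vanishes on the elements of $Y$ which are $p$-th powers in $M'$.

Then there are infinitely many primes $\mathfrak q$ of $M$, unramified and of degree one over $\Q$ and split completely in $M'$, with the following property. Some global character of $M$ has the local components $\psi_z$ on $Z$, is ramified at $\mathfrak q$, and is unramified outside $Z\cup\{\mathfrak q\}$.
\end{lemma}

The vanishing hypothesis is automatic when $M'=M(\mu_p)$.

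\begin{proof}
Identify $\mu_p$ with $\F_p$. By Kummer theory, $-\psi_Z$ is an element of $\Gal(M'(\sqrt[p]Y)/M')$. It is the Frobenius element of infinitely many primes of $M'$ which are unramified and of degree one over $\Q$. Let $\mathfrak q\notin Z$ lie under one of them. The power residue symbol is a non-zero character $\psi_{\mathfrak q}$ of the local units at $\mathfrak q$, and it equals $-\psi_Z$ on $Y$.

Let $J$ be the idele group of $M$ and $J_Z$ be the subgroup of ideles which are units outside $Z$. If an element of $J_Z$ has the form $\beta j^p$ with $\beta\in M^*$ and $j\in J$, then the class of $\beta$ is in $Y$. So the character $\psi_Z+\psi_{\mathfrak q}$ of $J_Z$ kills that element. Hence it extends to $J/M^*J^p$, and class field theory gives the required character.
\end{proof}

We now prove Theorem~\ref{main1}. Choose $T$ so that the $\lambda_v$, $v\in T$, are a basis of $B^*$. Since $|T|\geq\binom{m+1}2$, we can label each $v\in T$ by a pair $(a,b)$ with $0\leq a<b\leq m$, using every pair. Lemma~\ref{one} gives distinct tame primes $q_0,\dots,q_m\notin T$ and characters $\chi_0,\dots,\chi_m$ such that $\chi_c$ is ramified at $q_c$, is unramified outside $T\cup\{q_c\}$, and satisfies
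$$
\chi_c(\tau_v)=\delta_{ca},\qquad\chi_c(\sigma_v)=\delta_{cb}\qquad\text{if $v$ has the label $(a,b)$}.
$$
Put $S=T\cup\{q_0,\dots,q_m\}$. By Proposition~\ref{koch}, the $\chi_c$ are a basis of the characters of $G_S$. Their sum is ramified at every prime of $S$. Let $K$ be the field it defines.

The group $\Gamma=\Gal(L(K)/k)$ is a quotient of $G_S$ whose inertia groups at $S$ have order $p$. Each $\chi_c$ becomes unramified over $K$, so $\Gamma/\Gamma_{(2)}$ has a basis $e_0,\dots,e_m$ dual to the $\chi_c$. The elements $\tau_{q_c}$ generate $\Gamma$ and have order $p$, whence $\Gamma_{(2)}=\gamma_2(\Gamma)$. For $v\in T$, the elements $\tau_v$ and $\sigma_v$ commute in $\Gamma$. Thus $[e_a,e_b]=0$ in $\gamma_2(\Gamma)/\gamma_3(\Gamma)$ for all $a<b$. It follows that $\Gamma\cong\F_p^{m+1}$ and $G(K)\cong\F_p^m$, as required.

\section{Equivariant Erh\"ohungssysteme}\label{s3}

Let $F$ be the free pro-$p$ group on $x_1,\dots,x_m$, and let $\langle t\rangle$ be cyclic of order $p$. The kernel $H$ of the projection of the free pro-$p$ product $F*\langle t\rangle$ onto $\langle t\rangle$ is free on the $pm$ elements $y_{a,i}=t^ix_at^{-i}$. We put
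$$
\Pi=(F*\langle t\rangle)/H_{(3)},\qquad\bar H=H/H_{(3)},\qquad V=H/H_{(2)},\qquad W=H_{(2)}/H_{(3)}.
$$
The group $\Pi$ is finite, $W$ is central in $\bar H$, and $V$ and $W$ are modules over $\F_p[\langle t\rangle]$. The space $W$ is spanned by the $y_{a,i}^p$ and the commutators $[y_{a,i},y_{b,j}]$.

The group $P=F/F_{(3)}$ is a subgroup of $\Pi$, and $t\mapsto1$ defines a retraction $\epsilon:\Pi\to P$. It maps $W$ onto $W_0=F_{(2)}/F_{(3)}$, which is spanned by the $x_a^p$ and the $[x_a,x_b]$.

Let $W_{ab}$ be the span of all $[y_{a,i},y_{b,j}]$ with the given $a$ and $b$. As a module it is generated by the elements
$$
\kappa^i_{ab}=[y_{a,i},x_b],\qquad0\leq i<p.
$$

\begin{definition}
A submodule $R\subset W$ is an {\it equivariant Erh\"ohungssystem} (EES) if it contains all $y_{a,i}^p$ and
$$
W_{ab}\subset R+\sum_{c,d<b}W_{cd}+\sum_{c,d>a}W_{cd}\qquad\text{whenever $b\leq a$}.
$$
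\end{definition}

For one-dimensional $V_a$ and binomial relations, the next lemma goes back to Wisliceny \cite{Wis}.

\begin{lemma}\label{lie}
Let $\mathfrak g=\bigoplus_{n\geq1}\mathfrak g_n$ be a graded Lie algebra generated by $\mathfrak g_1=V_1+\dots+V_m$. Write $V_{<b}=\sum_{c<b}V_c$ and $V_{>a}=\sum_{c>a}V_c$. If
$$
[V_b,V_a]\subset[V_{<b},V_{<b}]+[V_{>a},V_{>a}]\qquad\text{whenever $b\leq a$},
$$
then $\mathfrak g_n=0$ for $n>2^{m-1}$.
\end{lemma}

\begin{proof}
Let $\mathfrak h_j$ be the subalgebra generated by $V_j,\dots,V_m$, so that $\mathfrak h_1=\mathfrak g$ and $\mathfrak h_{m+1}=0$. It is enough to show that $\mathfrak h_j\cap\mathfrak g_n\subset\mathfrak h_{j+1}$ for $n>2^{j-1}$.

Fix $j$ and put $\mathfrak h=\mathfrak h_{j+1}$. Give the elements of $V_b$ the weight $2^b$. Let $D_w$ be the span of the Lie monomials in elements of $V_1,\dots,V_{j-1}$ of total weight at most $w$. We prove by induction on $w$ that
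\begin{equation}\label{dw}
[D_w,V_a]\subset D_w+\mathfrak h\qquad\text{for all $a\geq j$}.
\end{equation}
Note that (\ref{dw}) makes $D_w+\mathfrak h$ an $\mathfrak h$-module. For a monomial of degree one, (\ref{dw}) follows from the hypothesis, since $[V_{<b},V_{<b}]\subset D_{2^b}$. Now let $f=[f',f'']$, where $f',f''$ have weights $w',w''$ with $w'+w''\leq w$, and let $y\in V_a$. By induction,
$$
[[f',y],f'']\in[D_{w'}+\mathfrak h,D_{w''}]\subset D_w+\mathfrak h.
$$
The same holds for $[f',[f'',y]]$, and the Jacobi identity gives (\ref{dw}).

Put $E=D_{2^j}+V_j+\mathfrak h$. By (\ref{dw}) and the hypothesis, $E$ is an $\mathfrak h$-module. In particular $[\mathfrak h,V_j]\subset E$, and therefore $[E,V_j]\subset E$. Hence $\mathfrak h_j\subset E$. Since $D_{2^j}+V_j$ lies in degrees at most $2^{j-1}$, we are done.
\end{proof}

\begin{corollary}\label{fin}
Let $G$ be a finitely generated pro-$p$ group such that $G/G_{(3)}$ is a quotient of $\bar H/R$, where $R$ is an EES. Then $G$ is finite.
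\end{corollary}

\begin{proof}
Since $G$ has generators whose $p$-th powers lie in $G_{(3)}$, we have $pG^{\rm ab}\subset p^2G^{\rm ab}$, and so $pG^{\rm ab}=0$. Thus all $\gamma_n(G)/\gamma_{n+1}(G)$ are $\F_p$-spaces, $G_{(2)}=\gamma_2(G)$ and $G_{(3)}=\gamma_3(G)$. Lemma~\ref{lie} applies to $\bigoplus_n\gamma_n(G)/\gamma_{n+1}(G)$, with $V_a$ spanned by the images of the $y_{a,i}$. So the lower central series of $G$ terminates, and its factors are finite.
\end{proof}

\begin{lemma}\label{ees}
There is an EES generated by at most $p(m^2+6m-3)/4$ elements whose images under $\epsilon$ span $W_0$.
\end{lemma}

\begin{proof}
Call a pair $(a,b)$ with $1\leq b<a\leq m$ {\it low} if $a+b<m$, {\it middle} if $m\leq a+b\leq m+2$, and {\it high} otherwise. The rule
$$
(a,b)\mapsto(c,d)=(b-1,\,m+1-a)
$$
is a bijection from the high pairs to the low pairs, and $d<c<b<a$. (It is the pattern of the relations $x_{n-1}x_{j+1}=x_jx_2$ in \cite{IS}.) Write $W$ additively, and let $R$ be generated by
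\begin{itemize}
\item $x_a^p$ and $\kappa^i_{aa}$ ($1\leq i<p$), for each $a$;
\item $\kappa^i_{ab}$ ($0\leq i<p$), for each middle pair $(a,b)$;
\item $\kappa^0_{ab}-\kappa^0_{cd}-\kappa^1_{cd}$ and $\kappa^i_{ab}-\kappa^i_{cd}$ ($1\leq i<p$), for each high pair $(a,b)$ with partner $(c,d)$.
\end{itemize}
Modulo $R$, the modules $W_{aa}$ and the middle $W_{ab}$ vanish, and $W_{ab}$ coincides with $W_{cd}$ for partners. So $R$ is an EES.

The images under $\epsilon$ of the generators of the third kind are $[x_a,x_b]-2[x_c,x_d]$ and $[x_a,x_b]-[x_c,x_d]$. They span both commutators, so the images of all the generators span $W_0$.

There are $\lfloor(m-2)^2/4\rfloor$ low pairs. Hence the number of generators is
$$
pm+p\left(\binom m2-\left\lfloor\frac{(m-2)^2}4\right\rfloor\right)\leq\frac{p(m^2+6m-3)}4.\qedhere
$$
\end{proof}

\section{The extension construction for a class field tower}

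In this section $k$ is an admissible field with $G(k)\cong\F_p^m$, $m\geq1$. We keep the notation of Section~\ref{s3} and put $n=\dim B$ and $s=2p$. The aim is a cyclic extension $K/k$ of degree $p$ for which $G(K)$ satisfies prescribed relations from $W$.

As in \cite{HMR2}, the relations of an unramified Galois group are represented by inertia elements at auxiliary primes. We choose those primes first, one at a time, in the manner of Scholz and Reichardt.

\begin{lemma}\label{aux}
There is an integer $n'$ with $\nu(k)-1\leq n'\leq n$, equal to $n$ if $p$ is odd, with the following property. Let $z_1,\dots,z_{n'}$ span $W_0$. Then there are a set $T=\{v_1,\dots,v_n\}$ of tame primes, whose forms are a basis of $B^*$, and a surjection $\phi_0:G_T\to P$ such that
\begin{itemize}
\item[\rm(a)] $|v_i|\equiv1\pmod{p^4}$, $\phi_0(\sigma_{v_i})=1$ and $\phi_0(\tau_{v_i})=z_i$ for $i\leq n'$;
\item[\rm(b)] $\phi_0(\tau_{v_i})\in W_0$ for $i>n'$.
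\end{itemize}
\end{lemma}

\begin{proof}
For odd $p$, put $B_0=0$. For $p=2$, let $B_0\subset B$ consist of the classes $\beta$ such that $\beta$ or $-\beta$ is a square in $L(k)$. Then $\dim B_0\leq m+1$. In both cases $n'=n-\dim B_0\geq\nu(k)-1$.

Suppose that $M/k$ is Galois with group $P$ and that $W_0$ has fixed field $L(k)$. Then
\begin{equation}\label{b0}
\text{every class in $k^*/k^{*p}$ which is a $p$-th power in $M(\mu_{p^4})$ lies in $B_0$.}
\end{equation}
Indeed, for odd $p$ the group $\Gal(M(\mu_{p^4})/k)$ is nilpotent, whereas $\Gal(k(\mu_p,\sqrt[p]\beta)/k)$ is not nilpotent if $\beta\notin k^{*p}$. For $p=2$, admissibility gives $M(\mu_{16})=M(\sqrt{-1})$, and all quadratic subextensions of $M$ lie in $L(k)$.

Choose $T_0$ so that the $\lambda_v$, $v\in T_0$, are a basis of $B^*$. By Proposition~\ref{koch}, $G_{T_0}$ has a minimal presentation on $F$ and has the same Frattini quotient as $G(k)$. So the $\hat\tau_v$ lie in $F_{(2)}$ and the relators lie in $F_{(3)}$. We obtain a surjection $\eta_0:G_{T_0}\to P$. The elements $\eta_0(\tau_v)$ span $W_0$, because $G(k)$ is elementary abelian. Thus the linear map
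$$
\omega:B\to W_0,\qquad\omega(\beta)=\sum_{v\in T_0}\lambda_v(\beta)\,\eta_0(\tau_v),
$$
is onto.

Both $B_0$ and $\ker\omega$ have codimension at least $\dim W_0$. A vector space is not a union of two proper subspaces, so we can build, one vector at a time, a subspace of dimension $\dim W_0$ meeting both of them trivially. Enlarge it to a complement $B'$ of $B_0$. Then $\omega(B')=W_0$, so $B'$ has a basis $\beta_1,\dots,\beta_{n'}$ with $\omega(\beta_i)=z_i$. Let $\beta_{n'+1},\dots,\beta_n$ be a basis of $B_0$, and write the dual basis of $B^*$ as $\beta_i^*=\sum_{v\in T_0}c_{iv}\lambda_v$.

For $i=1,\dots,n$ in turn, we choose a prime $v_i$ and a character $\chi_i$, and twist $\eta_{i-1}$ by the central element $\omega(\beta_i)$:
$$
\eta_i(g)=\eta_{i-1}(g)\,\omega(\beta_i)^{\chi_i(g)}.
$$
To get $v_i$ and $\chi_i$, apply Lemma~\ref{one} to $k$. At $v\in T_0$, prescribe any local character with value $-c_{iv}$ on $\tau_v$. At $v_1,\dots,v_{i-1}$ and above $p$ and $\infty$, prescribe the trivial character. Then $\psi_Z=-\beta_i^*$ on $B$. For $i>n'$, take $M'=k(\mu_p)$. For $i\leq n'$, take $M'=M(\mu_{p^4})$, where $M$ is the field cut out by $\eta_{i-1}$. This is allowed by (\ref{b0}), since $\beta_i^*$ vanishes on $B_0$.

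Normalize $\tau_{v_i}$ and $\sigma_{v_i}$ so that $\chi_i(\tau_{v_i})=1$ and $\chi_i(\sigma_{v_i})=0$. Reciprocity gives $\lambda_{v_i}=\beta_i^*$. For $v\in T_0$ we have $\sum_ic_{iv}\omega(\beta_i)=\eta_0(\tau_v)$, so $\phi_0=\eta_n$ is unramified at $T_0$. It agrees with $\eta_0$ modulo $W_0$ and is therefore surjective. Finally, the twists after the $i$-th one are trivial at $v_i$, which gives (a) and (b).
\end{proof}

Next we bring in the primes which may ramify in $K/k$. Chebotarev's theorem controls only those terms of a relation in which each new inertia generator occurs at most once. The following group records exactly these terms. It is a quotient of a cube group in the sense of Host and Kra \cite{HK}, and it plays the role of Milnor's link group \cite{Mil}.

Let $N=\ker\epsilon$ and $N_j=\gamma_j(N)$. The group $N$ is generated by the $P$-conjugates of $t$, so each $N_j/N_{j+1}$ is elementary abelian. Since $(t-1)^p$ kills $V$ and $W$, we have $\gamma_{p+1}(\Pi)\subset W$ and $\gamma_{2p+1}(\Pi)=1$. If $p=2$, the image of $N$ in $\Pi/W$ is generated by $t$ and $(t-1)V$, and is abelian. Thus
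\begin{equation}\label{nn}
N_{s+1}=1,\qquad\text{and}\qquad N_2\subset W\ \ \text{if $p=2$}.
\end{equation}

Let $Q$ be a finite set, and consider the group of all functions from the subsets of $Q$ to $\Pi$, with pointwise multiplication. For $I\subset Q$ and $a\in\Pi$, let $a^{[I]}(S)$ be $a$ if $I\subset S$ and $1$ otherwise. We abbreviate $a^{[\{q\}]}$ to $a^{[q]}$. Clearly
\begin{equation}\label{comm}
[a^{[I]},b^{[I']}]=[a,b]^{[I\cup I']}.
\end{equation}
Let $C$ be generated by the constants from $P$ and the $a^{[I]}$ with $I\neq\varnothing$, $a\in N_{|I|}$. Let $C^+$ be generated by the $a^{[I]}$ with $I\neq\varnothing$, $a\in N_{|I|+1}$. By (\ref{comm}), $C^+$ is normal in $C$. We put $U=C/C^+$ and denote the class of $t^{[q]}$ by $t_q$. The exponent of $U$ divides that of $\Pi$, which divides $p^3$.

For $Q'\subset Q$, replacing $f(S)$ by $f(S\cap Q')$ induces a retraction $e_{Q'}$ of $U$ onto a subgroup $U_{Q'}$. It fixes $P$ and the $t_q$ with $q\in Q'$, and kills the other $t_q$. In particular, $U_\varnothing=P$.

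\begin{lemma}\label{cube}
\begin{itemize}
\item[\rm(a)] The elements $x_1,\dots,x_m$ and $t_q$, $q\in Q$, form a minimal generating set of $U$.
\item[\rm(b)] If $q\notin Q'$, then $U_{Q'\cup\{q\}}=A\rtimes U_{Q'}$, where $A$ is an $\F_p[U_{Q'}]$-module generated by $t_q$.
\item[\rm(c)] List the non-empty $I\subset Q$ in any order of non-decreasing size. Then each element of $C^+$ is an ordered product $\prod_Ia_I^{[I]}$ with $a_I\in N_{|I|+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $I=\{q_1,\dots,q_j\}$. The group $N_j/N_{j+1}$ is generated by the commutators $a=[t^{g_1},\dots,t^{g_j}]$ with $g_i\in P$. By (\ref{comm}), the class of $a^{[I]}$ is $[t_{q_1}^{g_1},\dots,t_{q_j}^{g_j}]$. So our elements generate $U$. Now send $f\in C$ to the family consisting of $f(\varnothing)$ modulo $W_0$ and the $f(\{q\})$ modulo $\bar H$. This defines a homomorphism $U\to\F_p^{m+|Q|}$ which takes our elements to a basis.

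(b) The kernel $A$ of $e_{Q'}$ on $U_{Q'\cup\{q\}}$ is the normal closure of $t_q$. By (\ref{comm}), it lies in the subgroup generated by the classes of the $a^{[I]}$ with $q\in I$, $a\in N_{|I|}$. These classes are killed by $p$. They commute, since $|I\cup I'|<|I|+|I'|$ when $q\in I\cap I'$.

(c) By (\ref{comm}), the generators of $C^+$ belonging to any final segment of the list generate a normal subgroup. So we can split off the factors one after another.
\end{proof}

\begin{lemma}\label{lift}
Let $T$ and $\phi_0$ be as in Lemma~\ref{aux}. Let $u_1,\dots,u_n\in U$ satisfy $e_\varnothing(u_i)=\phi_0(\tau_{v_i})$ for all $i$, and $u_i\in P$ for $i>n'$. Then $Q$ can be identified with a set of tame primes disjoint from $T$ in such a way that some surjection $\phi:G_{T\cup Q}\to U$ has
$$
\phi(\tau_q)=t_q\quad(q\in Q),\qquad\phi(\tau_{v_i})=u_i\quad(1\leq i\leq n).
$$
\end{lemma}

\begin{proof}
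We choose the primes one at a time, starting from $\phi_0$. Suppose that those of $Q'\subset Q$ have been chosen, together with a surjection $\phi':G_{T\cup Q'}\to U'=U_{Q'}$ such that
$$
\phi'(\tau_q)=t_q\ \ (q\in Q'),\qquad\phi'(\tau_{v_i})=e_{Q'}(u_i)\ \ (i\leq n),\qquad\phi'(\sigma_{v_i})=1\ \ (i\leq n').
$$
Let $Q''=Q'\cup\{q\}$, where $q$ is a new index, and let $\Lambda=\F_p[U']$. By Lemma~\ref{cube}(b), the rule $1\mapsto t_q$ defines a surjection $\Lambda\rtimes U'\to U_{Q''}$ which is the identity on $U'$.

Let $M$ be the field cut out by $\phi'$. Regard $\phi'$ as a homomorphism on the absolute Galois group of $k$. Its lifts to $\Lambda\rtimes U'$, up to conjugation by $\Lambda$, are classified by $H^1(k,\Lambda)$. By Shapiro's lemma, they correspond to the characters $\psi$ of $M$. On the absolute Galois group of $M$, the lift takes values in $\Lambda$ and its coordinates are the conjugates of $\psi$. In the same way, the classes of local lifts at a place of $k$ correspond to the families of local characters at the places of $M$ above it, compatibly with localization.

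We prescribe local lifts as follows. For $i\leq n'$, send $\sigma_{v_i}$ to $1$ and $\tau_{v_i}$ to any preimage of $e_{Q''}(u_i)$ in $\Lambda\rtimes U'$. This respects the local relation, because the preimage has order dividing $p^4$ and $|v_i|\equiv1\pmod{p^4}$. At the other primes of $T\cup Q'$, and above $p$ and $\infty$, take $\phi'$ itself, with values in $U'\subset\Lambda\rtimes U'$.

Lemma~\ref{one}, applied to $M$ with $M'=M(\mu_p)$, gives a global lift with these local classes and one further ramified prime $\mathfrak q$ of $M$. Identify $q$ with the prime of $k$ below $\mathfrak q$. It is tame and splits completely in $M$, and $\psi$ is ramified at exactly one prime above it. So the lift sends $\tau_q$ to a non-zero multiple of an element of the basis $U'$ of $\Lambda$.

Composing with the map to $U_{Q''}$, we get $\phi'':G_{T\cup Q''}\to U_{Q''}$, which sends $\tau_q$ to a non-trivial power of a conjugate of $t_q$. It is onto modulo the Frattini subgroup, hence onto. After we conjugate the decomposition groups and renormalize $\tau_q$, it satisfies the displayed conditions for $Q''$.
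\end{proof}

The terms with a repeated prime remain unknown. They depend on fewer primes than the controlled terms of the same degree, so they can be overcome by a random choice of the latter. This idea is due to Smith \cite{Sm}.

\begin{lemma}\label{hit}
Let $D=D_1\supset D_2\supset\dots\supset D_{s+1}=1$ be a central series of a finite group, and let $Q_1,\dots,Q_s$ be sets of a sufficiently large size $\ell$. Then there are maps $g_j:Q_1\times\dots\times Q_j\to D_j$, $2\leq j\leq s$, with the following property. For any maps $a_J:\prod_{i\in J}Q_i\to D_{|J|+1}$, indexed by the non-empty $J\subset\{1,\dots,s\}$ and listed in any order, the function
$$
\Psi=g_2\cdots g_s\prod_Ja_J
$$
takes the value $1$ at some point of $Q_1\times\dots\times Q_s$.
\end{lemma}

\begin{proof}
Fix $0<\delta<1/(s|D|)$. Let $\mathcal A_j$ be the set of functions $Q_1\times\dots\times Q_j\to D$ which are products of at most $s+2^s$ functions, each independent of some variable. Then $|\mathcal A_j|\leq\exp(O(\ell^{j-1}))$.

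Choose the values of $g_j$ independently and uniformly in $D_j$. For a fixed $h\in\mathcal A_j$, Hoeffding's inequality shows that
\begin{equation}\label{hoef}
\#\{g_jh\in D_{j+1}\}\geq\frac{\#\{h\in D_j\}}{[D_j:D_{j+1}]}-\delta\ell^j
\end{equation}
fails with probability at most $\exp(-2\delta^2\ell^j)$. Here $\#$ counts points of $Q_1\times\dots\times Q_j$. So for large $\ell$ we can fix $g_j$ satisfying (\ref{hoef}) for all $h\in\mathcal A_j$.

Given the $a_J$, let $E_j$ be the set of points where $\Psi\in D_{j+1}$. Then $|E_1|=\ell^s$. Let $j\geq2$ and fix the last $s-j$ variables. Modulo $D_{j+1}$ the values of $g_j$ are central, and
$$
\Psi\equiv g_jh,\qquad\text{where}\quad h=g_2\cdots g_{j-1}\prod_{|J|<j}a_J\in\mathcal A_j.
$$
Summing (\ref{hoef}) over the fixed variables gives $|E_j|\geq|E_{j-1}|/[D_j:D_{j+1}]-\delta\ell^s$. Hence $|E_s|\geq(|D|^{-1}-s\delta)\ell^s>0$.
\end{proof}

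We can now carry out the construction.

\begin{theorem}\label{ext}
Let $k$ be admissible with $G(k)\cong\F_p^m$, $m\geq1$. Let $w_1,\dots,w_l\in W$, where $l\leq\nu(k)-2p$, and suppose that the $\epsilon(w_i)$ span $W_0$. Let $R$ be the submodule generated by the $w_i$. Then there is a cyclic extension $K/k$ of degree $p$, unramified at infinity, such that
\begin{itemize}
\item[\rm(a)] $d_p(K)\geq pm-2p^2$;
\item[\rm(b)] $G(K)/G(K)_{(3)}$ is a quotient of $\bar H/R$.
\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1}: the candidate primes. We have $n'\geq l+s-1$. Put $w_i=1$ for $l<i\leq n'$, and apply Lemma~\ref{aux} with $z_i=\epsilon(w_i)$. Apply Lemma~\ref{hit} with $D_j$ the direct product of $n'$ copies of $N_j$. This gives disjoint sets $Q_1,\dots,Q_s$ and maps $g_j=(g_{j,i})_{i\leq n'}$. Let $Q=Q_1\cup\dots\cup Q_s$. A {\it transversal} is a set $S=\{q_1,\dots,q_s\}$ with $q_j\in Q_j$.

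Call the indices $i(j)=l+j-1$, $2\leq j\leq s$, {\it special}. Define elements of $C$ by
$$
b_{i(j)}=\prod_{q\in Q_1}(t^{-1})^{[q]}\prod_{q\in Q_j}t^{[q]},\qquad b_i=z_i\prod_{q\in Q_1}(z_i^{-1}w_i)^{[q]}\quad\text{for the other $i\leq n'$}.
$$
Then $b_i(\varnothing)=z_i$, and $b_i(S)=w_i$ for each transversal $S$. For $i\leq n'$, put
$$
\tilde u_i=b_i\prod_{j=2}^s\ \prod_{(q_1,\dots,q_j)\in Q_1\times\dots\times Q_j}g_{j,i}(q_1,\dots,q_j)^{[\{q_1,\dots,q_j\}]},
$$
with the inner products taken in any order. For $i>n'$, let $\tilde u_i$ be the constant $\phi_0(\tau_{v_i})$. Apply Lemma~\ref{lift} to the classes $u_i\in U$ of the $\tilde u_i$. From now on $Q$ is a set of primes.

\smallskip
{\bf Step 2}: the choice of a transversal. By Proposition~\ref{koch} and Lemma~\ref{cube}(a), both $G_{T\cup Q}$ and $U$ need exactly $m+|Q|$ generators. So the $\tau_q$, $q\in Q$, together with $\phi$-preimages of the $x_a$, generate $G_{T\cup Q}$ minimally. Let $\mathcal F\to G_{T\cup Q}$ be the corresponding presentation, with free generators denoted $x_a$ and $\hat\tau_q$. Choose a lift $r_i\in\mathcal F$ of each $\tau_{v_i}$.

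Consider the homomorphism $\mathcal F\to C$ with $x_a\mapsto x_a$ and $\hat\tau_q\mapsto t^{[q]}$. Modulo $C^+$ it induces $\phi$. Hence it sends $r_i$ to $\tilde u_ic_i$ for some $c_i\in C^+$.

Expand each $c_i$ by Lemma~\ref{cube}(c), ordering the sets $I$ first by size and then according to which $Q_j$ they meet. On transversals, $(c_i)_{i\leq n'}$ then has the form $\prod_Ja_J$ of Lemma~\ref{hit}. So there is a transversal $S=\{q_1,\dots,q_s\}$ with $(\tilde u_ic_i)(S)=w_i$ for all $i\leq n'$. Indices $i>n'$ occur only for $p=2$, and for them $(\tilde u_ic_i)(S)\in W_0N_2\subset W$ by (\ref{nn}).

Let $\mathcal F_S$ be the quotient of $\mathcal F$ by the relations $\hat\tau_q=1$ for $q\notin S$ and $\hat\tau_q^p=1$ for $q\in S$. It is the free product of $F$ and $s$ groups of order $p$. Evaluation at $S$ gives a surjection $\pi:\mathcal F_S\to\Pi$ with $\pi(x_a)=x_a$ and $\pi(\hat\tau_{q_j})=t$. We have shown that
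\begin{equation}\label{rel}
\pi(r_i)=w_i\ \ \text{for $i\leq n'$},\qquad\pi(r_i)\in W\ \ \text{for all $i$}.
\end{equation}

\smallskip
{\bf Step 3}: the field $K$. Let $\Gamma$ be the Galois group of the maximal pro-$p$ extension of $k$ which is unramified outside $S$ and has inertia groups of order at most $p$. It is obtained from $G_{T\cup Q}$ by killing $\tau_v$ for $v\notin S$ and $\tau_q^p$ for $q\in S$. The local relation at $v\notin S$ follows from $\hat\tau_v=1$. So Proposition~\ref{koch} shows that $\Gamma$ is the quotient of $\mathcal F_S$ by the relators
$$
r_1,\dots,r_n\qquad\text{and}\qquad[\hat\sigma_q,\hat\tau_q],\quad q\in S.
$$
The images under $\pi$ of the $s$ commutators lie in $\bar H$. Let $V'$ be the submodule of $V$ which they generate, so that $\dim V'\leq ps=2p^2$. By (\ref{rel}), $\pi$ induces a surjection
$$
\Gamma\to(V/V')\rtimes\langle t\rangle.
$$
Let $K$ be the field defined by the resulting map $\Gamma\to\langle t\rangle$.

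The inertia groups at $S$ map isomorphically onto $\langle t\rangle$, so the field of $\Gamma$ is unramified over $K$. Conversely, $L(K)/k$ is a Galois pro-$p$ extension, unramified outside $S$, with inertia groups of order $p$ at $S$. Hence $\Gamma=\Gal(L(K)/k)$, and $G(K)$ maps onto $V/V'$. This proves (a).

\smallskip
{\bf Step 4}: the relations of $G(K)$. Let $\mathcal H=\pi^{-1}(\bar H)$, which maps onto $G(K)$. Put $\bar{\mathcal F}=\mathcal F_S/\mathcal H_{(3)}$. The kernel $E$ of the induced map $\bar{\mathcal F}\to\Pi$ is normally generated by the $s-1$ elements $\hat\tau_{q_j}\hat\tau_{q_1}^{-1}$. So $E/E^p[E,\bar{\mathcal F}]$ has dimension at most $s-1$.

By (\ref{rel}), the $s-1$ special relators $r_{i(j)}$ lie in $E$. The homomorphism in the proof of Lemma~\ref{cube}(a) and the definition of $b_{i(j)}$ show that $r_{i(j)}\equiv\hat\tau_{q_j}\hat\tau_{q_1}^{-1}$ modulo the Frattini subgroup of $\mathcal F_S$. This subgroup contains $\mathcal H_{(3)}$. So the special relators are linearly independent in the Frattini quotient of $\bar{\mathcal F}$. They are therefore a basis of $E/E^p[E,\bar{\mathcal F}]$, and they normally generate $E$.

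It follows that the surjection $\bar{\mathcal F}\to\Gamma/G(K)_{(3)}$ factors through $\Pi$. By (\ref{rel}) it kills $w_1,\dots,w_l$, and hence $R$. It maps $\bar H$ onto $G(K)/G(K)_{(3)}$, which proves (b).
\end{proof}

\section{Proof of Theorem~\ref{main2}}

We make three cyclic extensions of degree $p$, each unramified at infinity. Such an extension preserves admissibility and multiplies the number of infinite places by $p$. Write $\nu=\nu(k)$ and put
$$
m_1=\bigl\lfloor2\sqrt{\nu/p}\bigr\rfloor-2.
$$
Since $\nu\geq4p^3$, we have $m_1>2p$. Also $(m_1+2)^2\leq2\nu$, which gives $\binom{m_1+1}2\leq\nu-2$. By Theorem~\ref{main1}, there is $k_1/k$ with $G(k_1)\cong\F_p^{m_1}$.

Next take $m=m_1$ in Section~\ref{s3}. The whole module $W$ is generated by the $x_a^p$, the $\kappa^i_{aa}$ with $i\neq0$, and the $\kappa^i_{ab}$ with $b<a$. Their images span $W_0$, and their number is
$$
p\binom{m_1+1}2\leq p\nu-2p=\nu(k_1)-2p.
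$$
Theorem~\ref{ext} with $R=W$ gives $k_2/k_1$ such that $G(k_2)/G(k_2)_{(3)}$ is a quotient of $V$. Then $G(k_2)_{(2)}=G(k_2)_{(3)}$, which forces $G(k_2)_{(2)}=1$. Thus $G(k_2)\cong\F_p^{m_2}$, where
$$
0<pm_1-2p^2\leq m_2\leq pm_1.
$$

Finally take $m=m_2$. Since $m_2+3\leq pm_1+3\leq2\sqrt{p\nu}$, the EES of Lemma~\ref{ees} has at most
$$
\frac{p\,((m_2+3)^2-12)}4\leq p^2\nu-3p<\nu(k_2)-2p
$$
generators. Apply Theorem~\ref{ext} to $k_2$ and these generators, obtaining $K/k_2$. By Corollary~\ref{fin}, $G(K)$ is finite. Moreover $\nu(K)=p^3\nu$ and $m_1>2\sqrt{\nu/p}-3$, so that
$$
d_p(K)\geq pm_2-2p^2\geq p^2m_1-2p^3-2p^2>2\sqrt{\nu(K)}-2p^3-5p^2.
$$
Theorem~\ref{main2} is proved.

\bigskip

A few comments on the scope of the result are in order.

\begin{remark}
Abelian towers cannot give Theorem~\ref{main2}. A finite abelian $p$-group of rank $d$ needs $\binom{d+1}2$ relations, so $d_p(K)\leq1+\sqrt{2\nu(K)}$ whenever $G(K)$ is abelian. The field $k_2$ above shows that, for $p=2$, this bound too is sharp up to an additive constant.
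\end{remark}

\begin{remark}
Only $2p$ primes ramify in $K/k_2$, but they are selected from a much larger set of candidates. The proof gives no useful bound on the discriminant of $K$. It also says nothing about fields of a fixed small degree, such as quadratic fields.
\end{remark}

\begin{remark}
The constant $2p^3+5p^2$ comes mainly from the $2p$ commutator relations which we make no attempt to control in Step~3 of the proof of Theorem~\ref{ext}. The restriction on the degrees comes from the three extensions and from the need for a base field with $d_p(k)=0$. This suggests the following question.
\end{remark}

\begin{question}
Is there an absolute constant $c$ such that, for every prime $p$ and every $n$, some totally real field $K$ of degree $n$ has a finite $p$-class field tower and $d_p(K)\geq2\sqrt n-c$?
\end{question}

\end{document}
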